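\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{\bf Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\Span}{\operatorname{Span}}

\title{Many $p$-adic and finite Hurwitz zeta values\\ of a given weight are linearly independent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fix a prime $p$ and an integer $k\geq2$. We prove that, as $q\to\infty$, the $p$-adic Hurwitz zeta values $\zeta_p(k,a/q)$ with $a$ prime to $q$ span a rational vector space of dimension at least a constant times $(q/\log q)^{2/3}$. This is a power lower bound towards the $p$-adic form of the Chowla--Milnor conjecture; the criterion of Kawashima and Po\"els gives the order $\log q/\log\log q$ when $q$ is a power of $p$. We obtain the same bound for finite Hurwitz zeta values, in every weight $k\geq1$.

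The proof eliminates the irrational parts of many linear forms inside one determinant.
\end{abstract}

\section*{Introduction}

Let $k\geq2$ and $q\geq3$ be integers. The Chowla--Milnor conjecture \cite{Milnor} asserts that the $\varphi(q)$ real numbers $\zeta(k,a/q)$, with $1\leq a<q$ and $\gcd(a,q)=1$, are linearly independent over $\Q$. Half of the predicted dimension comes from algebraic multiples of $\pi^k$ and is well understood \cite{GMR}. For the other half, Lai and Li \cite{LaiLi} proved the lower bound $(1-o(1))\log q/\log2$. The recent preprint \cite{CM} studies these real spaces on the basis of an announced algebraic independence theorem for complex Dirichlet $L$-values.

We consider two non-archimedean counterparts of the problem. The results just quoted do not apply to them, and they have no easy half.

\bigskip

The first counterpart is $p$-adic. With $B_j$ the Bernoulli numbers ($B_1=-\frac12$), put
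\begin{equation}\label{eqdef}
\zeta_p(k,x)=\frac1{k-1}\sum_{j=0}^\infty\binom{1-k}{j}B_j\,x^{1-k-j}\qquad\text{for } x\in\Q_p\setminus\Z_p,
\end{equation}
and
\begin{equation}\label{eqdefbis}
\zeta_p(k,x)=p^{-k}\sum_{\substack{0\leq t<p\\ x+t\in\Z_p^\times}}\zeta_p\Big(k,\frac{x+t}{p}\Big)\qquad\text{for } x\in\Z_p.
\end{equation}
Up to a rational factor, \eqref{eqdef} is the $k$th derivative of Diamond's log gamma function \cite{Diamond}. It is the $p$-adic Hurwitz zeta function of \cite[\S11.2]{Cohen} with the Teichm\"uller factor removed. We write
$$\delta_p(k,q)=\dim_\Q\Span_\Q\Big(1,\ \zeta_p\Big(k,\frac aq\Big)\ :\ 1\leq a<q,\ \gcd(a,q)=1\Big).$$
The symmetry $\zeta_p(k,1-x)=(-1)^{k-1}\zeta_p(k,x)$ gives $\delta_p(k,q)\leq1+\varphi(q)/2$. The $p$-adic form of the Chowla--Milnor conjecture is that equality holds.

Calegari \cite{Calegari} and Beukers \cite{Beukers} proved the irrationality of several of these values in weights $2$ and $3$. When the weight varies, Sprang \cite{SprangL} obtained an analogue of the Ball--Rivoal theorem, and Lai and Sprang \cite{LaiSprang} found many irrational values; see also \cite{KPbis}. For a fixed weight and several arguments, the closest earlier result is the criterion of Kawashima and Po\"els \cite[Theorem 1.4]{KP}. Applied to the points $1/q+i/p^b$ with $0\leq i<p^b$, it has the following consequence.

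\begin{Th}[Kawashima--Po\"els]\label{thKP}
Let $p$ be a prime and $k\geq2$. There is $c>0$ such that $\delta_p(k,q)\geq c\log q/\log\log q$ for every sufficiently large power $q$ of $p$.
\end{Th}

The second counterpart lives in the Kaneko--Zagier ring of integers modulo infinitely large primes. For an infinite set $S$ of primes, consider the $\Q$-algebra
$$\calA_S=\Big(\prod_{\ell\in S}\F_\ell\Big)\Big/\Big(\bigoplus_{\ell\in S}\F_\ell\Big).$$
For a prime $\ell>k$, define a polynomial with $\ell$-integral coefficients in terms of Bernoulli polynomials by
$$\beta_{k,\ell}(X)=\frac1kB_{\ell-k}(X)\quad\text{if }k\geq2,\qquad \beta_{1,\ell}(X)=B_{\ell-1}(X)-B_{\ell-1}.$$
The \emph{finite Hurwitz zeta value} at $x\in\Q$ is $\zeta_S(k,x)=(\beta_{k,\ell}(x)\bmod\ell)_\ell\in\calA_S$. For $x=1$ and $k\geq2$ this is the finite zeta value $(B_{\ell-k}/k)_\ell$. For $k=1$ these values are expressed by Fermat quotients and their analogues in cyclotomic fields \cite{GS}. Unconditional non-vanishing results in this ring are very recent. Matsusaka \cite{Matsusaka} showed that one of the finite zeta values of weights $3$ and $5$ is non-zero, and Bachmann \cite{Bachmann} that there are infinitely many non-Wolstenholme and non-Wieferich primes. We have found no unbounded lower bound in the literature for the dimension in a fixed weight.

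\bigskip

Our results give a power of $q$ in both settings.

\begin{Th}\label{thp}
For any prime $p$ and any integers $k\geq2$ and $q\geq3$, we have
$$\delta_p(k,q)\geq\frac1{18}\bigg(\frac{q\log p}{kp\log q}\bigg)^{2/3}.$$
\end{Th}

\begin{Th}\label{thA}
Let $S$ be a set of primes of lower density $\eta>0$ among all primes. For any integers $k\geq1$ and $q\geq3$, we have
$$\dim_\Q\Span_\Q\Big(1,\ \zeta_S\Big(k,\frac aq\Big)\ :\ 1\leq a\leq q\Big)\geq\frac1{18}\bigg(\frac{\eta\,q}{k\log q}\bigg)^{2/3}.$$
\end{Th}

Unlike Theorem \ref{thKP}, Theorem \ref{thp} does not require the points $a/q$ to be $p$-adically large; for instance $q$ may be a prime different from $p$. On the other hand it falls short of the conjectured value $1+\varphi(q)/2$, which remains open, and it does not say which values are independent.

When $q$ is a power of $p$, the bound passes to the Kubota--Leopoldt $L$-values, even with coefficients in the field $\Q(\mu_{p^\infty})$ of all $p$-power roots of unity.

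\begin{Cor}\label{corL}
Let $p$ be a prime, $k,h\geq2$ and $K=\Q(\mu_{p^\infty})\subset\overline{\Q}_p$. As $\chi$ runs through the Dirichlet characters modulo $p^h$, the numbers $1$ and $L_p(k,\chi)$ span a $K$-vector space of dimension at least
$$\frac1{18\,\varphi(p-1)}\bigg(\frac{p^{h-1}}{kh}\bigg)^{2/3}.$$
\end{Cor}

Both theorems come from one construction. Let $\delta$ be the dimension to be bounded. We combine the Hurwitz zeta values at the points $(my+b)/q$, with coefficients that are polynomials in $y$. This gives a linear form for each integer $y$ in a long interval. We expand these forms in a basis that starts with $1$, and build an integer determinant in which the other $\delta-1$ coordinates are eliminated. The determinant is highly divisible: by $p$ in the first setting, because the forms are analytic in $y$, and by many primes $\ell$ in the second, because they are periodic in $y$ modulo $\ell$. The exponent $2/3$ comes from using about $q$ translations $b$ together with about $\sqrt\delta$ dilations $m$.

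Several ingredients are known. Dilations are used to eliminate zeta values in \cite{Zudilin, Sprang, FSZ, LaiYu}. The removal of the denominators of Hurwitz partial sums by suitably placed zeros appears in \cite{Sprang} and \cite[Lemma 2]{FSZ}. Fischler \cite{Fischler} obtained a power lower bound for the span of odd zeta values from non-explicit linear forms and Shidlovskii's lemma; our Lemma \ref{leminterp} adapts the stabilization argument behind that lemma \cite{Shidlovskii} to a difference equation. The $p$-adic estimate is of the kind used for Laurent's interpolation determinants \cite{Laurent}, and periodicity modulo all primes is exploited in \cite{PZ}. Determinants have recently been applied to real and finite zeta values in \cite{Fauzan, FLSZ, Tuma}. In \cite{FLSZ}, as here, non-vanishing rests on a difference equation with no rational solution.

\bigskip

The linear forms are defined in \S\ref{secforms}. We bound their denominators and their size in \S\ref{secarith}, and prove the two divisibility properties in \S\ref{seclocal}. The non-zero determinant is produced in \S\ref{secdet}. The elimination is carried out in \S\ref{secelim}, which contains the proofs of Theorems \ref{thp} and \ref{thA} and of Corollary \ref{corL}.

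\section{Construction of the linear forms}\label{secforms}

We first put the two settings in a common form. For $x\in\Q_p\setminus\Z_p$ and a positive integer $m$ prime to $p$, the standard functional equations \cite[\S11.2]{Cohen} read
\begin{equation}\label{eqfunc}
\zeta_p(k,x)-\zeta_p(k,x+1)=x^{-k},\qquad \sum_{j=0}^{m-1}\zeta_p\Big(k,\frac{x+j}m\Big)=m^k\zeta_p(k,x).
\end{equation}
By \eqref{eqdefbis} both equations extend to $x\in\Z_p$, provided $x^{-k}$ is replaced by $0$ when $x\in p\Z_p$.

Fix $k$ and $q$. We define an integer $u$ and a sequence $(Z(a))_{a\geq1}$ as follows.
\begin{itemize}
\item In the \emph{$p$-adic case}, $u=p$. We put $Z(a)=q^{-k}\zeta_p(k,a/q)$ if $p\nmid\gcd(a,q)$, and $Z(a)=0$ otherwise.
\item In the \emph{finite case}, $u=1$ and $Z(a)=q^{-k}\zeta_S(k,a/q)$.
\end{itemize}
Let $\eps(a)=1$ if $\gcd(a,u)=1$, and $\eps(a)=0$ otherwise. In both cases
\begin{equation}\label{eqdiff}
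Z(a)-Z(a+q)=\eps(a)\,a^{-k}\qquad(a\geq1).
\end{equation}
In the finite case this follows from $B_n(X+1)-B_n(X)=nX^{n-1}$, which gives
\begin{equation}\label{eqdiffmod}
\beta_{k,\ell}(x)-\beta_{k,\ell}(x+1)=x^{-k}\qquad\text{for }x\in\F_\ell^\times.
\end{equation}

Let $\delta$ be the dimension of the $\Q$-span of $1$ and all the $Z(a)$. In the finite case it is the dimension in Theorem \ref{thA}, by \eqref{eqdiff}. The next lemma is proved as its real analogue in \cite{LaiLi}.

\begin{Lem}\label{lemprim}
In the $p$-adic case, $\delta=\delta_p(k,q)$.
\end{Lem}

\begin{proof}
By \eqref{eqfunc}, the class $f(x)$ of $\zeta_p(k,x)$ in $\Q_p/\Q$ is a function of $x\in\Q/\Z$. Let $U(q')$ be the span of its values at the points of exact order $q'$. If $p\nmid\gcd(a,q)$, the order $q'$ of $a/q$ is such that $q/q'$ is prime to $p$. So it suffices to show that $U(q')\subset U(\ell q')$ for every $q'\geq1$ and every prime $\ell\neq p$.

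Let $x$ have order $q'$. Then $\ell^kf(x)$ is the sum of $f(x')$ over the solutions of $\ell x'=x$. If $\ell\mid q'$, all solutions have order $\ell q'$ and we are done. Otherwise exactly one solution $x'$ has order $q'$, the others have order $\ell q'$, and $f(x')\equiv\ell^kf(x)$ modulo $U(\ell q')$. The map $x\mapsto x'$ permutes the points of order $q'$. Following a cycle of length $c$ we get $(\ell^{kc}-1)f(x)\in U(\ell q')$.
\end{proof}

Choose a basis $\xi_0=1,\xi_1,\dots,\xi_{\delta-1}$ of the span, and write $Z(a)=\sum_iZ_i(a)\xi_i$ with $Z_i(a)\in\Q$. The sequence $Z_0$ satisfies \eqref{eqdiff}, whereas $Z_1,\dots,Z_{\delta-1}$ have period $q$. Let $A\geq1$ be a common denominator of the numbers $Z_i(a)$ with $0\leq i<\delta$ and $1\leq a\leq q$.

\bigskip

Put $D=\lceil2\sqrt\delta\,\rceil$, so that $D\leq3\sqrt\delta$. Let $\Lambda$ be the set of polynomials
$$\lambda(y)=my+b\qquad\text{with}\quad m\in\{u,2u,\dots,Du\},\quad 1\leq b\leq q,\quad\gcd(m,b)=1.$$
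Whenever $\lambda\in\Lambda$ occurs in a formula, $m$ and $b$ denote its coefficients. The cardinality $r$ of $\Lambda$ satisfies
\begin{equation}\label{eqr}
r\geq Dq/4.
\end{equation}
Indeed, a prime $\ell$ divides both $m/u$ and $b$ for at most $Dq/\ell^2$ of the $Dq$ possible pairs, and $\sum_\ell\ell^{-2}<\frac12$. This settles the case $u=1$. If $u=p$ we discard instead, for $\ell=p$, all pairs with $p\mid b$. The proportion that remains is at least $\frac12-(\frac1p-\frac1{p^2})\geq\frac14$.

Now let $n$ be a positive integer. It will tend to infinity while all the data above stay fixed, and the symbols $O$ and $o$ refer to this limit. Set
$$N=qn,\qquad M=uDn,\qquad W_\lambda(y)=\frac{q^M}{M!}\prod_{t=1}^M\big(\lambda(y)-tq\big)\quad(\lambda\in\Lambda).$$
We write vectors of $\Q(y)^{r+1}$ as $P=P_*e_*+\sum_{\lambda\in\Lambda}P_\lambda e_\lambda$. Let $\calP$ be the $\Q[y]$-module of vectors with polynomial entries such that $W_\lambda^{k+1}$ divides $P_\lambda$ for every $\lambda$. For $P\in\calP$ and an integer $y\geq0$, our linear form is
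\begin{equation}\label{eqF}
F(P,y)=P_*(y)+\sum_{\lambda\in\Lambda}P_\lambda(y)\,Z(\lambda(y))=\sum_{i=0}^{\delta-1}F_i(P,y)\,\xi_i,\qquad F_i(P,y)\in\Q.
\end{equation}

The degree of a polynomial vector is the largest degree of its entries. For an integer $L\geq(k+2)M$, the elements of $\calP$ of degree less than $L$ form a $\Q$-vector space $\calP_L$. It has a basis $\calB_L$ consisting of
$$\binom yj e_*\quad(0\leq j<L)\qquad\text{and}\qquad\binom yjW_\lambda(y)^{k+1}e_\lambda\quad(\lambda\in\Lambda,\ 0\leq j<L-(k+1)M).$$
With $d_M=\operatorname{lcm}(1,\dots,M)$, we collect the coefficients of the linear forms in the row vectors
$$\bff_i(y)=\big(A\,d_M^k\,F_i(P,y)\big)_{P\in\calB_L}\qquad(0\leq i<\delta,\ 0\leq y<N).$$

\section{Arithmetic and size of the coefficients}\label{secarith}

The denominator of $Z_0(\lambda(y))$ may contain primes as large as $qM$. The factor $W_\lambda$ reduces it to a divisor of $Ad_M^k$.

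\begin{Lem}\label{lemarith}
For $\lambda\in\Lambda$, $0\leq i<\delta$ and $0\leq y<N$, we have
\begin{equation}\label{eqint}
W_\lambda(y)\in\Z\qquad\text{and}\qquad A\,d_M^k\,W_\lambda(y)^k\,Z_i(\lambda(y))\in\Z.
\end{equation}
In particular the rows $\bff_i(y)$ have integer entries. If $L=(k+2)M+O(1)$, these entries are at most $q^{9kM+o(n)}$ in absolute value.
\end{Lem}

\begin{proof}
Put $a=\lambda(y)$ and $x=a/q$. Since $1\leq a\leq q(M+1)$, we can write $a=a_0+t_0q$ with $1\leq a_0\leq q$ and $0\leq t_0\leq M$. Then
\begin{equation}\label{eqred}
Z_0(a)=Z_0(a_0)-\sum_{t=1}^{t_0}\frac{\eps(a-tq)}{(a-tq)^k}\qquad\text{and}\qquad Z_i(a)=Z_i(a_0)\quad(i\geq1).
\end{equation}
To prove \eqref{eqint} it is therefore enough to show that $W_\lambda(y)$ and $d_MW_\lambda(y)/(a-tq)$, for $1\leq t\leq t_0$, are $\ell$-integral for every prime $\ell$.

If $\ell\mid q$ this holds because $q^M/M!$ is $\ell$-integral. If $\ell\nmid q$ then $x\in\Z_\ell$, and we use the identities
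$$W_\lambda(y)=q^{2M}\binom{x-1}{M},\qquad\frac{W_\lambda(y)}{a-tq}=q^{2M-1}\binom{x-1}{t-1}\binom{x-t-1}{M-t}\frac{(t-1)!\,(M-t)!}{M!}.$$
The binomial coefficients lie in $\Z_\ell$. The last fraction equals $\int_0^1z^{t-1}(1-z)^{M-t}\,\mathrm{d}z$, so it lies in $d_M^{-1}\Z$. This proves \eqref{eqint}.

\bigskip

We turn to the size. As $t_0\leq x\leq t_0+1$, we have $\prod_{t=1}^M|x-t|\leq t_0!\,(M-t_0)!\leq M!$, hence $|W_\lambda(y)|\leq q^{2M}$. For $j<L$ we have $\binom yj\leq q^jn^j/j!\leq q^Le^n$. Moreover $Z_i(a)=O(n)$ by \eqref{eqred}, and $d_M=e^{M+o(n)}$ by the prime number theorem. So the entries are at most
$$e^{kM+n+o(n)}\,q^{L+2(k+1)M}\leq q^{(4k+5)M+o(n)}\leq q^{9kM+o(n)},$$
where we used $n\leq M$ and $q>e$.
\end{proof}

\section{Local estimates of the linear forms}\label{seclocal}

In this section the two cases are treated separately. We begin with the $p$-adic one, where the finite differences of high order of $F(P,y)$ are small.

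\begin{Lem}\label{lempadic}
In the $p$-adic case there is an integer $c\geq0$, independent of $n$ and $L$, such that
$$v_p\bigg(\sum_{y=0}^\nu(-1)^{\nu-y}\binom\nu yF(P,y)\bigg)\geq\nu-L-c\qquad\text{for all }P\in\calB_L\text{ and }0\leq\nu<N.$$
\end{Lem}

\begin{proof}
Let $x=(my+b')/q'$, where $m$ and $q'$ are positive multiples of $p$ and $b'$ is an integer prime to $p$. For any $j\geq1$,
$$x^{-j}=(q'/b')^j\,(1+my/b')^{-j}\in p^j\,\Z_p[[py]].$$
Since $pB_j\in\Z_p$ for all $j$, it follows from \eqref{eqdef} that $p(k-1)\zeta_p(k,x)$ is given by a series in $\Z_p[[py]]$.

Let $\lambda\in\Lambda$, so that $p\mid m$ and $p\nmid b$. If $p\mid q$, the above applies to $x=\lambda(y)/q$. If $p\nmid q$, formula \eqref{eqdefbis} expresses $Z(\lambda(y))$ through the points $x=(my+b+tq)/(pq)$ with $0\leq t<p$ and $p\nmid b+tq$, to which it also applies. Hence $Z(\lambda(y))$ is given by a series in $p^{-c}\Z_p[[py]]$, for some $c\geq0$ depending only on $p$, $k$ and $q$.

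For $P\in\calB_L$ we can thus write $F(P,y)=G(y)g(y)$, where $g\in p^{-c}\Z_p[[py]]$ and $G$ is a polynomial of degree less than $L$ with integer values at $0,\dots,N-1$. If $\nu\leq L$ the claim is now clear. Otherwise let $g_1$ be the sum of the terms of $g$ of degree less than $\nu-L$. The polynomial $Gg_1$ has degree less than $\nu$, so its $\nu$th difference is zero. The remaining function $G\cdot(g-g_1)$ takes values in $p^{\nu-L-c}\Z_p$ at $0,\dots,\nu$.
\end{proof}

In the finite case, fix a representative $(\xi_{i,\ell})_{\ell\in S}$ of each $\xi_i$, with $\xi_{0,\ell}=1$.

\begin{Lem}\label{lemfinite}
In the finite case, if $n$ is sufficiently large then the following holds for every prime $\ell\in S$ with $\ell>L$. For $0\leq y<N$, the vector
$$\sum_{i=0}^{\delta-1}\xi_{i,\ell}\,\bff_i(y),$$
with entries in $\F_\ell$, depends only on the class of $y$ modulo $\ell$.
\end{Lem}

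\begin{proof}
As $\ell>L>n$, we may assume that $\ell>k$ and $\ell\nmid Aq$. Put $z(a)=q^{-k}\beta_{k,\ell}(a/q)\in\F_\ell$; this depends only on $a$ modulo $\ell$. We may also assume that
\begin{equation}\label{eqcomp}
z(a)=\sum_{i=0}^{\delta-1}Z_i(a)\,\xi_{i,\ell}\quad\text{in }\F_\ell
\end{equation}
for $1\leq a\leq q$, since each of these $q$ identities fails for only finitely many $\ell\in S$.

We claim that for $P\in\calB_L$ the corresponding entry of the vector in the lemma is
\begin{equation}\label{eqentry}
A\,d_M^k\Big(P_*(y)+\sum_{\lambda\in\Lambda}P_\lambda(y)\,z(\lambda(y))\Big).
\end{equation}
This will prove the lemma, because the polynomials $P_*$ and $P_\lambda$ have $\ell$-integral coefficients when $\ell>L>M$.

The claim is obvious for $P=\binom yje_*$. Let $P=\binom yjW_\lambda^{k+1}e_\lambda$ and $a=\lambda(y)$. If $\ell\mid W_\lambda(y)$, then \eqref{eqentry} is zero. So is the corresponding entry of each $\bff_i(y)$ modulo $\ell$, since by \eqref{eqint} it is an integer multiple of $W_\lambda(y)$. If $\ell\nmid W_\lambda(y)$, then $\ell$ divides none of the integers $a-tq$ with $1\leq t\leq M$. By \eqref{eqdiffmod} and \eqref{eqred}, the identity \eqref{eqcomp} then extends from $a_0$ to $a$, and the claim follows.
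\end{proof}

\section{A non-zero determinant}\label{secdet}

We have to show that the rows $\bff_0(y)$ are linearly independent modulo the other rows, although nothing is known about the rational numbers $Z_i(a)$ with $a\leq q$. We use the shift $y\mapsto y+q$. Since $u\mid m$, Eq.~\eqref{eqdiff} gives
$$Z(\lambda(y))-Z(\lambda(y+q))=R_\lambda(y),\qquad\text{where}\quad R_\lambda(y)=\sum_{t=0}^{m-1}\frac{\eps(b+tq)}{(my+b+tq)^k}.$$
Define an additive map $\sigma$ on $\Q(y)^{r+1}$ by
$$(\sigma P)_\lambda(y)=P_\lambda(y+q),\qquad(\sigma P)_*(y)=P_*(y+q)-\sum_{\lambda\in\Lambda}P_\lambda(y+q)R_\lambda(y).$$
It satisfies $\sigma(gP)=g(y+q)\,\sigma P$ for $g\in\Q(y)$. If $P\in\calP$, then $\sigma P$ has no pole at any integer $y\geq0$. So \eqref{eqF} makes sense for $\sigma P$, and
\begin{equation}\label{eqshift}
F(\sigma P,y)=F(P,y+q).
\end{equation}

\begin{Lem}\label{lemstable}
Every non-zero $\Q(y)$-subspace $V$ of $\Q(y)^{r+1}$ such that $\sigma V\subset V$ contains $e_*$.
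\end{Lem}

\begin{proof}
Assume that $e_*\notin V$, so that every non-zero $P\in V$ has a non-zero coordinate $P_\lambda$. Choose a non-zero $P\in V$ with as few such coordinates as possible, and normalize one of them to $1$. The vector $\sigma P-P\in V$ has fewer such coordinates, so it is zero. Each $P_\lambda$ is then a periodic rational function, that is, a constant $c_\lambda$, and
\begin{equation}\label{eqtele}
\sum_{\lambda\in\Lambda}c_\lambda R_\lambda(y)=P_*(y+q)-P_*(y).
\end{equation}
Among the $\lambda$ with $c_\lambda\neq0$, take $\lambda=my+b$ with $m$ maximal. On each side of \eqref{eqtele}, add up the coefficients of $(y-\alpha)^{-k}$ in the partial fraction expansion, over all $\alpha\in-b/m+q\Z$. On the right the sum telescopes to $0$.

On the left, consider $\lambda'=m'y+b'$ with $c_{\lambda'}\neq0$, and a pole $-(b'+tq)/m'$ of $R_{\lambda'}$ that lies in $-b/m+q\Z$. Its exact denominator is $m$, because $\gcd(m,b)=1$. As $m'\leq m$ we get $m'=m$, and then $b'+tq\equiv b\pmod{mq}$. Both sides of this congruence lie between $1$ and $mq$, so they are equal; hence $t=0$ and $b'=b$. The sum on the left is therefore $c_\lambda\eps(b)m^{-k}$. It is not zero, since $b$ is prime to $m$ and thus to $u$. This is a contradiction.
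\end{proof}

\begin{Lem}\label{leminterp}
For each $n$ there is an integer $L\geq(k+2)M$, with $L=(k+2)M+O(1)$, that has the following property. For any $w_0,\dots,w_{N-1}\in\Q$ there exists $P\in\calP_L$ such that
$$F_0(P,y)=w_y\quad\text{and}\quad F_1(P,y)=\dots=F_{\delta-1}(P,y)=0\qquad(0\leq y<N).$$
\end{Lem}

\begin{proof}
Let $\calK$ be the $\Q[y]$-module of all $P\in\calP$ such that $F(P,y)=0$ for $0\leq y<N$. It is cut out by $\delta N$ linear equations over $\Q$. Let $V_L$ be the $\Q(y)$-span of $\calK\cap\calP_L$. For $L_0=(k+2)M$, Eq.~\eqref{eqr} gives
$$\dim\calP_{L_0}>rM\geq\tfrac14D^2qn\geq\delta N,$$
so that $V_{L_0}\neq0$.

Consider the polynomial
$$T(y)=\prod_{j=N-q}^{N-1}(y-j)\cdot\prod_{\lambda\in\Lambda}\prod_{t=0}^{m-1}\big(\lambda(y)+tq\big)^k\big(\lambda(y)-(M-t)q\big)^{k+1}.$$
Its degree $\tau$ does not depend on $n$. We check that $P\in\calK\cap\calP_L$ implies $T\sigma P\in\calK\cap\calP_{L+\tau}$.
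\begin{itemize}
\item The polynomial $T$ clears the denominators of all the $R_\lambda$. So $T\sigma P$ has polynomial entries, of degree less than $L+\tau$.
\item The polynomial $W_\lambda(y+q)$ contains the factors $\lambda(y)-tq$ with $1\leq t\leq M-m$, and $T$ contains those with $M-m<t\leq M$ to the power $k+1$. So $T\sigma P\in\calP$.
\item By \eqref{eqshift} we have $F(T\sigma P,y)=T(y)F(P,y+q)$, which vanishes for $0\leq y<N$.
\end{itemize}
Consequently $\sigma V_L\subset V_{L+\tau}$. The spaces $V_{L_0+j\tau}$, for $0\leq j\leq r+1$, form an increasing chain of non-zero subspaces of $\Q(y)^{r+1}$. Hence $V_L=V_{L+\tau}$ for some $L=L_0+j\tau$ with $j\leq r$. We fix this $L$. By Lemma \ref{lemstable}, the space $V_L$ contains $e_*$.

\bigskip

Call the coefficient of $y^{\deg P}$ the \emph{leading vector} of a non-zero polynomial vector $P$. Among the bases $P^{(1)},\dots,P^{(s)}$ of $V_L$ contained in $\calK\cap\calP_L$, choose one for which the sum of the degrees is minimal. Its leading vectors are linearly independent over $\Q$. Indeed, given a relation with coefficients $c_j$, let $P^{(j_0)}$ have the largest degree among the vectors with $c_j\neq0$. Replacing it by $\sum_jc_jy^{\deg P^{(j_0)}-\deg P^{(j)}}P^{(j)}$ would decrease the sum of the degrees.

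Polynomial vectors with independent leading vectors are independent over $\Q(y)$. Since $\dim V_L=s$, the leading vector of any non-zero $P\in V_L\cap\calP$ is a linear combination of those of $P^{(1)},\dots,P^{(s)}$. If $\deg P\geq L$, we can therefore lower the degree of $P$ by subtracting a $\Q[y]$-linear combination of the $P^{(j)}$. By induction, every element of $V_L\cap\calP$ is congruent modulo $\calK$ to an element of $\calP_L$.

It remains to apply this to $He_*$, where $H\in\Q[y]$ is any polynomial with $H(y)=w_y$ for $0\leq y<N$.
\end{proof}

From now on $L$ is the integer given by Lemma \ref{leminterp}. Let $\Gamma$ be the additive group generated by the rows $\bff_i(y)$ with $1\leq i<\delta$ and $0\leq y<N$. It is free, of rank $\rho\leq(\delta-1)N$. By Lemma \ref{leminterp}, the rows $\bff_0(0),\dots,\bff_0(N-1)$ are linearly independent modulo the $\Q$-span of $\Gamma$. So the integer matrix formed by these $N$ rows, followed by a $\Z$-basis of $\Gamma$, has rank $N+\rho$. We select $N+\rho$ of its columns with non-zero determinant, and denote this determinant by $\Delta_n$.

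\begin{Lem}\label{lemupper}
The non-zero integers $\Delta_n$ satisfy
$$\limsup_{n\to\infty}\frac{\log|\Delta_n|}{n^2}\leq9k\,\delta\,uD\,q\log q.$$
\end{Lem}

\begin{proof}
Replace the basis of $\Gamma$ by $\rho$ linearly independent rows taken among its generators $\bff_i(y)$. This multiplies $\Delta_n$ by a non-zero integer. The new determinant has order at most $\delta N$, and Lemma \ref{lemarith} applies to all its entries. Hence $|\Delta_n|\leq(\delta N)!\;q^{(9kM+o(n))\delta N}$.
\end{proof}

\section{Elimination of the irrational parts}\label{secelim}

For $i\geq1$, the row $\bff_i(y)$, restricted to the selected columns, is an integer combination of the last $\rho$ rows of $\Delta_n$. So we may add any multiple of it to the row $\bff_0(y)$ without changing the determinant or the rank, both over $\Q_p$ and over $\F_\ell$. In this way the integer $\Delta_n$ inherits the divisibility properties of the full linear forms.

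\begin{proof}[Proof of Theorem \ref{thp}]
If $q<p$ the stated bound is less than $1$, so we assume that $q\geq p$. We work in the $p$-adic case, where $\delta=\delta_p(k,q)$ by Lemma \ref{lemprim}.

Add $\sum_{i\geq1}\xi_i\bff_i(y)$ to the row $\bff_0(y)$, for each $y$. The entries of the first $N$ rows become $Ad_M^kF(P,y)$. Next replace these rows by their differences of orders $\nu=0,\dots,N-1$ at $y=0$; this is a unitriangular transformation. The last $\rho$ rows are integral, so Lemma \ref{lempadic} gives
$$v_p(\Delta_n)\geq\sum_{\nu=0}^{N-1}(\nu-L-c)=\Big(\frac{q^2}2-(k+2)pDq\Big)n^2+O(n).$$
As $\Delta_n$ is a non-zero integer, $\log|\Delta_n|\geq v_p(\Delta_n)\log p$. Comparing with Lemma \ref{lemupper} and dividing by $q$, we obtain
$$\frac q2\log p\leq9k\delta pD\log q+(k+2)pD\log p\leq12k\delta pD\log q\leq36kp\,\delta^{3/2}\log q.$$
The theorem follows, because $72^{2/3}<18$.
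\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
We work in the finite case, with $n$ large. Let $\ell\in S$ satisfy $L<\ell<N$. Reduce the matrix of $\Delta_n$ modulo $\ell$, and add $\sum_{i\geq1}\xi_{i,\ell}\bff_i(y)$ to the row $\bff_0(y)$, for each $y$. By Lemma \ref{lemfinite}, at most $\ell$ of the first $N$ rows are then distinct. So the matrix has corank at least $N-\ell$ modulo $\ell$, and its Smith normal form shows that $\ell^{N-\ell}$ divides $\Delta_n$.

Let $\theta_S(x)$ be the sum of $\log\ell$ over the primes $\ell\leq x$ in $S$. By the prime number theorem, $\theta_S(x)\geq(\eta+o(1))x$ as $x\to\infty$, and $\theta_S(L)\leq L+o(n)$. Therefore
$$\log|\Delta_n|\geq\sum_{\substack{\ell\in S\\L<\ell<N}}(N-\ell)\log\ell\geq\int_0^N\theta_S(x)\,\mathrm{d}x-N\theta_S(L)\geq\Big(\frac{\eta q^2}2-(k+2)Dq+o(1)\Big)n^2.$$
Now Lemma \ref{lemupper} yields
$$\frac{\eta q}2\leq9k\delta D\log q+(k+2)D\leq36k\,\delta^{3/2}\log q,$$
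and we conclude as before.
\end{proof}

\begin{Rem}
The numbers $Z_i(a)$ with $a\leq q$ may have arbitrarily large height. They are fixed before $n$ tends to infinity, so they contribute only $O(n)$ to the bound for $\log|\Delta_n|$. This is why the two theorems hold for all values of the parameters, with an absolute constant.
\end{Rem}

\begin{proof}[Proof of Corollary \ref{corL}]
Let $q=p^h$, and let $\omega$ be the Teichm\"uller character, of conductor $4$ if $p=2$. For every character $\chi$ modulo $q$, the formula of \cite[Theorem 5.11]{Washington} reads
$$L_p(k,\chi\omega^{1-k})=q^{-k}\sum_{\substack{1\leq a<q\\p\nmid a}}\chi(a)\,\zeta_p\Big(k,\frac aq\Big).$$
The map $\chi\mapsto\chi\omega^{1-k}$ permutes these characters. Let $E=\Q(\mu_{p-1})$, viewed inside $\Q_p$. By orthogonality of characters, $1$ and the $L_p(k,\chi)$ span the same space over the compositum $EK$ as $1$ and the $\zeta_p(k,a/q)$.

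The latter numbers lie in $\Q_p$, and their span over $E$ has dimension at least $\delta_p(k,q)/\varphi(p-1)$. The cyclotomic polynomials of $p$-power order are irreducible over $\Q_p$, so $EK$ and $\Q_p$ are linearly disjoint over $E$. The dimension is thus the same over $EK$ as over $E$. Finally, numbers that are independent over $EK$ are independent over $K$, and Theorem \ref{thp} gives the stated bound.
\end{proof}

\end{document}
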